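\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,lmodern}
\usepackage[bottom=3cm, top=3cm, left=3.2cm, right=3.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hei}{\mathbb{H}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hess}{D^2_{\mathrm{H}}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sob}{W^{2,p}_{\mathrm{H}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Failure of the $L^Q$ maximum principle in the Heisenberg groups]{Failure of the $L^Q$ Aleksandrov--Bakelman--Pucci estimate in the Heisenberg groups}
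\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Danielli, Garofalo and Nhieu conjectured that horizontally elliptic operators in non-divergence form on a Carnot group satisfy an Aleksandrov--Bakelman--Pucci estimate with the $L^Q$ norm, where $Q$ is the homogeneous dimension. We disprove this in every Heisenberg group $\hei^n$. For a fixed, sufficiently large ellipticity ratio the estimate fails in $L^p$ whenever $p<Q+\frac14$. In $\hei^1$, where $Q=4$, it fails up to $p=\frac{24}{5}$. In the same range we construct non-zero, compactly supported solutions of the homogeneous equation with second horizontal derivatives in $L^p$. The proof exploits the lack of symmetry of the horizontal Hessian at characteristic points, in frames adapted to a degenerating Hessian.
\end{abstract}

\maketitle

\section{Introduction and statements}

Let $\hei^n$ be the Heisenberg group, with horizontal frame $X_1,\dots,X_{2n}$ and homogeneous dimension $Q=2n+2$. On a non-empty bounded open set $\Omega\subset\hei^n$, consider the operator
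\begin{equation}\label{eq:op}
L_a=\sum_{j,k=1}^{2n}a_{jk}X_jX_k,\qquad I\le a\le\Lambda I,
\end{equation}
where $a$ is a measurable field of symmetric matrices. In $\R^m$, the theory of such operators rests on the Aleksandrov--Bakelman--Pucci (ABP) estimate, which controls a function through its boundary values and the $L^m$ norm of $L_au$, whatever the value of $\Lambda$ \cite[Thm.\ 9.1]{GilTru}. Its counterpart in $\hei^n$ would read
\begin{equation}\label{eq:abp}
\sup_\Omega u\le\sup_{\partial\Omega}u+C\,\|L_au\|_{L^p(\Omega)},\qquad C=C(n,p,\Lambda,\Omega).
\end{equation}

Danielli, Garofalo and Nhieu \cite{DGN} proved that, for each $p<Q$, estimate \eqref{eq:abp} is false if $\Lambda$ is large. Their examples are singular at a single point, and they conjectured that the estimate is true for $p=Q$. As far as we know, no counterexample with $p\ge Q$ has been found since.

The problem motivated several maximum principles for horizontally convex functions \cite{GM,GarTou,BCK}. It has also long been regarded as the obstacle to a Krylov--Safonov theory for \eqref{eq:op}, and the Harnack inequalities of \cite{GutTou,AGT} avoid it through additional assumptions on $a$. For kinetic equations with rough coefficients, Aleksandrov-type estimates were obtained very recently in \cite{LMM,LMMNSZ}.

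\medskip

We show that $Q$ is not the right exponent. Denote by $\hess u$ the symmetrized horizontal Hessian. The mechanism is easiest to see for horizontally convex functions, where only non-degenerate Hessians are involved. In \cite{DGN} it is shown that $\sup|u|$ is not controlled by $\int|\det\hess u|$. Our first result rules out, among others, the power $Q/2n$ of the determinant, which is the one matching the conjecture.

\begin{thm}\label{thm:intro1}
Let $\Omega\subset\hei^n$ be the Euclidean unit ball and let $1\le p<Q+1$. There are $u_k\in C^\infty(\overline\Omega)$, with $\hess u_k>0$ in $\overline\Omega$ and $u_k=0$ on $\partial\Omega$, such that
\[
u_k(0)\to-1\qquad\text{and}\qquad\big\|(\det\hess u_k)^{1/2n}\big\|_{L^p(\Omega)}\to0 .
\]
\end{thm}

This says nothing yet about a fixed $\Lambda$. To reach uniformly elliptic equations one has to drive the Hessian across the set of degenerate matrices, while keeping its $L^p$ norm bounded. We can do so in the range
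\begin{equation}\label{eq:range}
1\le p<Q+\tfrac14\quad\text{if }n\ge2,\qquad\qquad1\le p\le Q+\tfrac45\quad\text{if }n=1 .
\end{equation}
The following is our main result. Here $\sob$ is the horizontal Sobolev space.

\begin{thm}\label{thm:intro2}
Let $n\ge1$ and let $p$ satisfy \eqref{eq:range}. There is $\Lambda=\Lambda(n,p)$ with the following property. For every $\Omega$ there are measurable coefficients $a$ as in \eqref{eq:op} and a continuous function $u\in\sob(\Omega)$, compactly supported in $\Omega$, such that
\[
L_au=0\quad\text{a.e.\ in }\Omega\qquad\text{and}\qquad\sup_\Omega u>0 .
\]
\end{thm}

In particular, the Dirichlet problem for \eqref{eq:op} may have more than one solution in $W^{2,Q}_{\mathrm H}(\Omega)\cap C(\overline\Omega)$. The construction also disproves the conjecture of \cite{DGN} in its weakest form, as an a priori estimate for smooth functions and smooth coefficients.

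\begin{thm}\label{thm:intro3}
Let $n$, $p$ and $\Lambda$ be as in Theorem \ref{thm:intro2}. For every $\Omega$ there are $u_k\in C_c^\infty(\Omega)$ and smooth coefficients $a_k$, with $I\le a_k\le\Lambda I$, such that
\[
\sup_\Omega u_k=1\qquad\text{and}\qquad\|L_{a_k}u_k\|_{L^p(\Omega)}\to0 .
\]
Hence \eqref{eq:abp} with $p=Q$ is false in every Heisenberg group.
\end{thm}

Our construction bears some resemblance to an idea of Rossi \cite{Rossi}, introduced to study the mean curvature of surfaces in $\hei^1$. At a characteristic point the bracket relation prevents the horizontal Hessian from being symmetric. When this Hessian is degenerate, Rossi exploits the asymmetry by passing to a frame adapted to the kernel and giving different weights to the two directions. Our test functions oscillate across the planes $\{z=\mathrm{const}\}$ and are concentrated near the characteristic points of those planes, with weights adapted to a given, nearly degenerate, matrix. The skew part of their Hessian produces a negative term with no Euclidean analogue, see \eqref{eq:gain}.

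The ingredients have the following origins. Formula \eqref{eq:gain} is an instance of the integral identity behind the Monge--Amp\`ere operator of \cite{GM,GarTou}, and the test functions are the usual ground states of twisted Laplacians. The iteration is a form of convex integration, a method used in \cite{AFS} to find critical exponents for elliptic equations in the plane. Steering it by a special homogeneous function is in the spirit of Burkholder \cite{Burk}.

\begin{rmk}
We obtain Theorems \ref{thm:intro1} and \ref{thm:intro2} from two approximation statements, Theorems \ref{thm:convex} and \ref{thm:main}. The latter shows that \emph{every} smooth function is a uniform limit of $\sob$ solutions of equations $L_au=0$, with the same boundary data and a fixed $\Lambda$. We do not claim that the range \eqref{eq:range} is optimal, and our results do not exclude \eqref{eq:abp} for larger $p$.
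\end{rmk}

\section{Preliminaries}\label{sec:prel}

Throughout, $m=2n$, so that $Q=m+2$. We write $\Sym$ for the space of real symmetric $m\times m$ matrices and $\Sym_+$ for the open cone of positive definite ones. The norm $|A|$ of a real or complex matrix is the Hilbert--Schmidt norm. Integrals are taken with respect to the Lebesgue measure.

\subsection*{The Heisenberg group}
Let $J=\left(\begin{smallmatrix}0&I_n\\-I_n&0\end{smallmatrix}\right)$. The group $\hei^n$ is $\R^m\times\R$ with the product $(x,z)(x',z')=(x+x',z+z'+\frac12\langle x,Jx'\rangle)$ and the dilations $\delta_r(x,z)=(rx,r^2z)$. The left-invariant horizontal frame is
\[
X_j=\partial_{x_j}-\tfrac12(Jx)_j\,\partial_z,\qquad[X_j,X_k]=J_{jk}\,\partial_z .
\]
For $e\in\R^m$ we set $X_e=\sum_je^jX_j$. If $V_1,\dots,V_m$ are the fields corresponding to the columns of an invertible matrix $P$, then, in the coordinates $x=Py$,
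\begin{equation}\label{eq:frame}
V_j=\partial_{y_j}-\tfrac12(\Theta y)_j\,\partial_z,\qquad[V_j,V_k]=\Theta_{jk}\,\partial_z,\qquad\Theta=P^TJP .
\end{equation}

Let $\ball=\{|x|^4+16z^2<1\}$ and $\ball(q,r)=q\,\delta_r(\ball)$. These are the balls of a distance for which the Lebesgue measure is doubling. Thus the Vitali covering theorem and the Lebesgue differentiation theorem apply to them \cite[Ch.\ 1]{Hei}.

\subsection*{Horizontal Hessian}
We write $\nabla u=(X_ju)_j$, $\nabla^2u=(X_jX_ku)_{j,k}$, and we let $\hess u$ be the symmetric part of $\nabla^2u$. Then
\[
L_au=\tr(a\,\hess u),\qquad\langle\hess u\,e,e\rangle=X_eX_eu .
\]
Since the $X_j$ are divergence-free, $\int\hess\psi=0$ for all $\psi\in C_c^\infty(\hei^n)$. The space $\sob(\Omega)$ consists of the functions $u$ such that $u$, $\nabla u$ and $\nabla^2u$ belong to $L^p(\Omega)$.

\subsection*{Reducibility}
Let $\U\subset\Sym$ be an open cone, and let $F\colon\U\to[0,\infty)$ be upper semicontinuous and positively homogeneous of degree $p\ge1$. For real $\psi\in C_c^\infty(\ball)$, put
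\[
F^\psi(A)=\frac1{|\ball|}\int_\ball F(A+\hess\psi).
\]
This is defined on the open set of those $A$ for which $A+\hess\psi$ takes values in $\U$. As $F$ is locally bounded, Fatou's lemma shows that $F^\psi$ is upper semicontinuous.

\begin{defn}
The function $F$ is \emph{reducible} at $A\in\U$ if $F^\psi(A)<F(A)$ for some $\psi$.
\end{defn}

In other words, the horizontal analogue of Morrey's quasiconvexity fails at $A$.

\subsection{A general reduction step}
The next lemma converts reducibility into a definite decrease of the integral of $F(\hess u)$.

\begin{lem}\label{lem:step}
Let $K\subset\U\setminus\{0\}$ be a cone such that $K_1=K\cap\{|A|=1\}$ is compact. Assume that $F|_K$ is continuous and positive, and that $F$ is reducible at every point of $K$. Then there are $\theta\in(0,1)$ and $C>0$ for which the following holds. Let $u\in C^\infty(\overline\Omega)$ satisfy $\hess u(\overline\Omega)\subset\U$, let $\eta>0$, and set
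\[
\mathcal I(u)=\int_{\{\hess u\in K\}}F(\hess u).
\]
Then there is $\phi\in C_c^\infty(\Omega)$ such that $|\phi|+|\nabla\phi|\le\eta$, $\hess(u+\phi)(\overline\Omega)\subset\U$, and
\begin{equation}\label{eq:step}
\int_\Omega F(\hess(u+\phi))\le\int_\Omega F(\hess u)-\theta\,\mathcal I(u),\qquad\int_\Omega|\nabla^2\phi|^p\le C\,\mathcal I(u).
\end{equation}
\end{lem}

\begin{proof}
For fixed $\psi$ and $\theta$, the inequality
\begin{equation}\label{eq:unif}
F^\psi(A)<(1-2\theta)F(A)
\end{equation}
defines a relatively open subset of $K_1$. By compactness, there are $\theta>0$ and a finite family of test functions such that every $A\in K_1$ satisfies \eqref{eq:unif} for some $\psi$ in the family.

We may assume $\mathcal I(u)>0$. Let $S=\{q\in\Omega:\hess u(q)\in K\}$, and let $q\in S$ be a Lebesgue point of $\mathbf 1_SF(\hess u)$. Put $A=\hess u(q)$, take the test function $\psi$ associated with $A/|A|$, and define
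\[
\phi_{q,r}(q')=r^2|A|\,\psi\big(\delta_{1/r}(q^{-1}q')\big).
\]
As $r\to0$, the map $q'\mapsto\hess(u+\phi_{q,r})(q\,\delta_rq')$ converges to $A+|A|\hess\psi$ uniformly on $\ball$. Fatou's lemma, homogeneity and \eqref{eq:unif} give
\[
\limsup_{r\to0}\frac1{|\ball(q,r)|}\int_{\ball(q,r)}F(\hess(u+\phi_{q,r}))<(1-2\theta)F(A).
\]
Moreover $|\nabla^2\phi_{q,r}|^p\le C'F(A)$, where $C'$ depends only on the finite family and on $\min_{K_1}F$. The averages of $\mathbf 1_SF(\hess u)$ on $\ball(q,r)$ tend to $F(A)$. Hence, for all small $r$,
\begin{align*}
\int_{\ball(q,r)}F(\hess(u+\phi_{q,r}))&\le(1-2\theta)\int_{\ball(q,r)\cap S}F(\hess u),\\
\int_{\ball(q,r)}|\nabla^2\phi_{q,r}|^p&\le2C'\int_{\ball(q,r)\cap S}F(\hess u).
\end{align*}
For small $r$ we also have $\overline{\ball(q,r)}\subset\Omega$ and $|\phi_{q,r}|+|\nabla\phi_{q,r}|\le\eta$, and the Hessian of $u+\phi_{q,r}$ takes values in $\U$. By Vitali's theorem, finitely many disjoint balls with all these properties carry at least half of the integral $\mathcal I(u)$. The sum $\phi$ of the corresponding functions $\phi_{q,r}$ satisfies \eqref{eq:step}.
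\end{proof}

\section{Reducibility at non-degenerate Hessians}\label{sec:nondeg}

We measure how close $A\in\Sym_+$ is to being degenerate by
\[
s=s(A)=\log\frac{\tr A}{m(\det A)^{1/m}}\ge0 .
\]
Given a smooth $h\colon\R\to\R$, we study the $p$-homogeneous function
\begin{equation}\label{eq:Phi}
\Phi(A)=(\det A)^{p/m}e^{h(s(A))},\qquad A\in\Sym_+ .
\end{equation}

Fix $A\in\Sym_+$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_m$ and orthonormal eigenvectors $e_1,\dots,e_m$. The \emph{frame adapted to $A$} and its bracket matrix $\omega$ are
\[
Y_j=\lambda_j^{-1/2}X_{e_j},\qquad[Y_j,Y_k]=\omega_{jk}\,\partial_z,\qquad\omega_{jk}=\frac{\langle e_j,Je_k\rangle}{\sqrt{\lambda_j\lambda_k}} .
\]
We write $B^\psi_{jk}=\frac12(Y_jY_k+Y_kY_j)\psi$ for the Hessian of $\psi$ in this frame, and we set
\[
l_j=\frac{\lambda_j}{\tr A},\qquad\ell(B)=\sum_{j=1}^ml_jB_{jj},\qquad\beta=h'(s),\qquad\gamma=\frac{p-\beta}m .
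\]
Finally, for a complex symmetric matrix $B$, define
\begin{equation}\label{eq:q}
\begin{split}
\q_0(B)&=|\gamma\tr B+\beta\ell(B)|^2-\gamma|B|^2-\beta|\ell(B)|^2,\\
\q(B)&=\q_0(B)+h''(s)\,\big|\ell(B)-\tfrac1m\tr B\big|^2 .
\end{split}
\end{equation}

\begin{lem}\label{lem:second}
If $\int\q(B^\psi)<0$ for some complex-valued $\psi\in C_c^\infty(\hei^n)$, then $\Phi$ is reducible at $A$.
\end{lem}

\begin{proof}
Passing to the real or imaginary part and dilating, we may assume that $\psi$ is real and supported in $\ball$. Write $B=B^\psi$. Along $r\mapsto A+r\hess\psi$, the first two derivatives at $r=0$ of $\log\det$ are $\tr B$ and $-|B|^2$. Those of $\log\tr$ are $\ell(B)$ and $-\ell(B)^2$. Therefore the second derivative of $\Phi$ equals $\Phi(A)\q(B)$. Since $\int\hess\psi=0$, we get
\[
\Phi^{r\psi}(A)=\Phi(A)\Big(1+\frac{r^2}{2|\ball|}\int\q(B^\psi)\Big)+O(r^3),
\]
which is less than $\Phi(A)$ for small $r>0$.
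\end{proof}

We now construct the test functions. Given weights $w_1,\dots,w_m>0$, let $W=\diag(w_j)$ and
\begin{equation}\label{eq:weights}
\Theta=W^{1/2}\omega W^{1/2},\qquad M=(\Theta^T\Theta)^{1/2},\qquad R=W^{-1/2}MW^{-1/2},\qquad\tau=\tr M .
\end{equation}
The matrices $M$ and $R$ are positive definite, because $\omega$ is invertible.

\begin{lem}\label{lem:gauss}
For every choice of weights there is a random complex symmetric matrix $B$ such that
\begin{gather}
\sum_jw_jB_{jj}=-\tau,\qquad\E B=-R,\label{eq:first}\\
\begin{aligned}
\re\E\big[B_{jj}\overline{B_{kk}}\big]&=R_{jj}R_{kk}+2R_{jk}^2-2\omega_{jk}^2,\\
\E|B_{jk}|^2&=R_{jj}R_{kk}+2R_{jk}^2+\omega_{jk}^2,
\end{aligned}\label{eq:moments}
\end{gather}
and such that $\Phi$ is reducible at $A$ whenever $\E\,\q(B)<0$.
\end{lem}

\begin{proof}
The fields $V_j=\sqrt{w_j}\,Y_j$ have bracket matrix $\Theta$, so they take the form \eqref{eq:frame} in suitable coordinates $(y,z)$. The matrix $M$ commutes with $\Theta$, and $M^2=-\Theta^2$. Hence the Hermitian matrix $G=M+\ii\Theta$ satisfies
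\begin{equation}\label{eq:G}
G^TG=GG^T=0,\qquad G^2=2MG .
\end{equation}
Let $\varphi=\exp\big(2\ii z-\frac12\langle My,y\rangle\big)$ and $\zeta=Gy$. Then $V_j\varphi=-\zeta_j\varphi$, and
\[
\tfrac12(V_jV_k+V_kV_j)\varphi=(\zeta_j\zeta_k-M_{jk})\varphi .
\]
Thus $B^\varphi=B\varphi$, where $B=\xi\xi^T-R$ and $\xi=W^{-1/2}\zeta$.

We regard $B=B(y)$ as a random matrix, the law of $y$ being proportional to $|\varphi|^2dy$. So $y$ is a centered Gaussian vector with covariance $(2M)^{-1}$. By \eqref{eq:G},
\[
\sum_j\zeta_j^2=0,\qquad\E[\xi\xi^T]=0,\qquad\Gamma:=\E[\xi\xi^*]=W^{-1/2}GW^{-1/2}=R+\ii\omega .
\]
The first two identities give \eqref{eq:first}. Wick's formula for fourth moments gives
\[
\E\big[B_{jk}\overline{B_{j'k'}}\big]=R_{jk}R_{j'k'}+\Gamma_{jj'}\Gamma_{kk'}+\Gamma_{jk'}\Gamma_{kj'},
\]
which contains \eqref{eq:moments}.

Now take a real $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and let $\psi_r=\chi(|y|/r)\chi(z/r)\varphi$ for $r\ge1$. Then
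\[
B^{\psi_r}=\chi(|y|/r)\chi(z/r)\,B\varphi+O\big(r^{-1}(1+|y|)^2|\varphi|\big),
\]
and all terms vanish for $|z|\ge r$. It follows that $r^{-1}\int\q(B^{\psi_r})$ converges, as $r\to\infty$, to a positive multiple of $\E\,\q(B)$. Lemma \ref{lem:second} concludes the proof.
\end{proof}

Summing \eqref{eq:moments} over $j$ and $k$, we find
\begin{equation}\label{eq:gain}
\E|B|^2=\E|\tr B|^2+3|\omega|^2 .
\end{equation}
Consequently, writing $\ell=\ell(B)$,
\begin{equation}\label{eq:Eq}
\E\,\q_0(B)=\gamma(\gamma-1)\E|\tr B|^2+2\gamma\beta\re\E\big[\bar\ell\tr B\big]+\beta(\beta-1)\E|\ell|^2-3\gamma|\omega|^2 .
\end{equation}
Since $|R|\le\tr R$ and $\tau=\sum_jw_jR_{jj}$, we also have
\begin{equation}\label{eq:size}
\E|B|^2\le3(\tr R)^2+|\omega|^2,\qquad\text{and}\qquad\tr R\le\tau\ \text{ if all }w_j\ge1 .
\end{equation}

Equal weights are enough for the result on convex functions.

\begin{thm}\label{thm:convex}
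Let $1\le p<Q+1$, let $v\in C^\infty(\overline\Omega)$ satisfy $\hess v>0$ in $\overline\Omega$, and let $\eta>0$. Then there is $u\in v+C_c^\infty(\Omega)$ such that
\[
\hess u>0\ \text{ in }\overline\Omega,\qquad|u-v|\le\eta,\qquad\int_\Omega(\det\hess u)^{p/m}\le\eta .
\]
\end{thm}

\begin{proof}
By H\"older's inequality we may assume $p>Q$. Take $h(s)=\eps s$ with $\eps\in(0,1)$, so that $\beta=\eps$, $\gamma>1$ and $\q=\q_0$. Choose all $w_j=1$. Then $\tr B=-\tau$ and $\tau^2\le m|M|^2=m|\omega|^2$. By \eqref{eq:Eq} and \eqref{eq:size},
\[
\E\,\q(B)\le\gamma(p-m-3)|\omega|^2+C\eps|\omega|^2,\qquad C=C(n,p).
\]
As $p<m+3$, we can fix $\eps$ so that $\Phi$ is reducible at every point of $\Sym_+$.

Let $s_0>0$. We apply Lemma \ref{lem:step} repeatedly, with $\U=\Sym_+$, $F=\Phi$ and $K=\{s\le s_0\}$, starting from $u_0=v$ and using the tolerance $2^{-k-1}\eta$ at step $k$. This yields $u_k\in v+C_c^\infty(\Omega)$ with $\hess u_k>0$ and $|u_k-v|\le\eta$. By \eqref{eq:step} the integrals $\int\Phi(\hess u_k)$ do not increase and $\sum_k\mathcal I(u_k)<\infty$. Since $(\det A)^{p/m}=e^{-\eps s}\Phi(A)$,
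\[
\int_\Omega(\det\hess u_k)^{p/m}\le\mathcal I(u_k)+e^{-\eps s_0}\int_\Omega\Phi(\hess v).
\]
It remains to choose first $s_0$ and then $k$ large.
\end{proof}

Theorem \ref{thm:intro1} follows by taking $v=|x|^2+z^2-1$, for which $\hess v\ge2I$.

\section{Reducibility up to degenerate Hessians and the maximum principle}\label{sec:deg}

The function $\Phi$ used above vanishes on degenerate matrices, so it does not control $|\hess u|^p$. We replace it by one that stays positive there. Because $\Omega$ is bounded, it suffices to prove Theorems \ref{thm:intro2} and \ref{thm:intro3} when
\begin{equation}\label{eq:range2}
n\ge2\ \text{ and }\ Q<p<Q+\tfrac14,\qquad\text{or}\qquad n=1\ \text{ and }\ p=\tfrac{24}5 .
\end{equation}
We assume this from now on. Set $\det_+A=\det A$ if $A\ge0$, and $\det_+A=0$ otherwise. For $0<\eps\le\frac19$, define
\begin{equation}\label{eq:Phi2}
\Phi(A)=\Big(({\det}_+A)^{\eps/m}+\eps\Big(\frac{\tr A}m\Big)^{\eps}\Big)^{p/\eps},\qquad\tr A>0 .
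\end{equation}
This function is continuous, positive and $p$-homogeneous on the half-space $\{\tr A>0\}$. On $\Sym_+$ it has the form \eqref{eq:Phi}, with $h(s)=\frac p\eps\log(1+\eps e^{\eps s})$.

\begin{lem}\label{lem:key}
If $\eps=\eps(n,p)$ is small enough, then $\Phi|_{\Sym_+}$ is reducible at every $A\in\Sym_+$.
\end{lem}

\begin{proof}
We use the notation of Section \ref{sec:nondeg}. All constants in the $O(\cdot)$ terms depend only on $n$ and $p$, and in particular not on $A$. Differentiating $h$, we find
\begin{equation}\label{eq:slopes}
0<\beta<p,\qquad0<m\gamma<p,\qquad\beta=\eps e^{\eps s}m\gamma,\qquad0<h''(s)=\frac{\eps\beta m\gamma}p\le\eps m\gamma .
\end{equation}
Thus $\beta$ is small unless $A$ is nearly degenerate. To quantify this, let
\[
\rho^2=\sum_{j,k}l_jl_k\,\omega_{jk}^2=\frac{|J|^2}{(\tr A)^2}=\frac m{(\tr A)^2}.
\]
The arithmetic-geometric mean inequality gives $|\omega|^2\ge m|\det\omega|^{2/m}=m(\det A)^{-2/m}$, so that $\rho\le e^{-s}|\omega|/m$. Similarly $l_m\le e^{-s}/m$, because $\lambda_m\le(\det A)^{1/m}$. By \eqref{eq:slopes},
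\begin{equation}\label{eq:small}
\beta\,l_m\le\eps\gamma,\qquad\beta\rho\le\eps\gamma|\omega|,\qquad\rho\le|\omega| .
\end{equation}

\medskip
\emph{Case 1: $\gamma\le1-3\eps$.} Here a plane wave in the most degenerate direction suffices. Fix $0\ne\chi\in C_c^\infty(\hei^n)$ and let
\[
\psi_r=-r^{-2}\lambda_m\,\chi\,e^{\ii r\langle x,e_m\rangle},\qquad B_0=\diag(0,\dots,0,1).
\]
Then $B^{\psi_r}-\chi e^{\ii r\langle x,e_m\rangle}B_0\to0$ uniformly as $r\to\infty$, and hence $\int\q(B^{\psi_r})\to\q(B_0)\int|\chi|^2$. Using $0<l_m\le1/m$, \eqref{eq:slopes} and \eqref{eq:small}, we obtain
\[
\q(B_0)\le(\gamma+\beta l_m)^2-\gamma+\frac{h''(s)}{m^2}\le\gamma\Big((1-3\eps)(1+\eps)^2-1+\frac\eps m\Big)<0 .
\]
So Lemma \ref{lem:second} applies.

\medskip
\emph{Case 2: $\gamma>1-3\eps$ and $n=1$.} Put $\kappa=\gamma+\beta=p-\gamma$. By \eqref{eq:small}, replacing $\ell(B)$ with $B_{11}$ changes $\q_0(B)$ by $O(\eps)|B|^2$. Since $h''=O(\eps)$,
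\[
\q(B)=\kappa(\kappa-1)|B_{11}|^2+\gamma(\gamma-1)|B_{22}|^2+2\kappa\gamma\re\big(B_{11}\overline{B_{22}}\big)-2\gamma|B_{12}|^2+O(\eps)|B|^2 .
\]
Take the weights $(w_1,w_2)=(\sigma,1)$, so that $R=|\omega_{12}|\diag(\sigma^{-1/2},\sigma^{1/2})$. By \eqref{eq:moments},
\[
\E\,\q(B)=g(\gamma,\sigma)\,\omega_{12}^2+O(\eps)\E|B|^2,
\]
where
\[
g(\gamma,\sigma)=\frac{3\kappa(\kappa-1)}\sigma+3\gamma(\gamma-1)\sigma-2\gamma(\kappa+2).
\]
For $\gamma\in[1,\frac{12}5]$, we have $\inf_\sigma g(\gamma,\sigma)<0$ if and only if
\[
\gamma(\kappa+2)^2-9(\gamma-1)\kappa(\kappa-1)>0 .
\]
Writing $\gamma=2-b$ and $\kappa=\frac{14}5+b$, with $b\in[-\frac25,1]$, the left-hand side becomes
\[
\tfrac1{25}\big(18+3b+(620+200b)\,b^2\big),
\]
which is positive. By compactness, there are $c_0>0$ and finitely many values of $\sigma$, independent of $\eps$, such that for each $\gamma$ in a neighborhood of $[1,\frac{12}5]$ one of them gives $g\le-c_0$. For these values $\E|B|^2=O(\omega_{12}^2)$, by \eqref{eq:size}. Hence $\E\,\q(B)<0$ if $\eps$ is small, and Lemma \ref{lem:gauss} applies.

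\medskip
\emph{Case 3: $\gamma>1-3\eps$ and $n\ge2$.} We take the weights
\[
w_j=1+t\,l_j,\qquad t=\tfrac23m\beta .
\]
We first estimate $\tau$. The matrix $U=\Theta M^{-1}$ is orthogonal, and $\tau=\tr(U^T\Theta)$. Therefore
\[
\tau=\sum_{j,k}U_{jk}\sqrt{w_jw_k}\,\omega_{jk}\le\sum_{j,k}|U_{jk}|\Big(\sqrt{1+tl_j+tl_k}+t\sqrt{l_jl_k}\Big)|\omega_{jk}| .
\]
The rows and columns of $U$ are unit vectors and $\sum_jl_j=1$, so the Cauchy--Schwarz inequality gives $\tau\le\sqrt{m+2t}\,|\omega|+\sqrt m\,t\rho$. By \eqref{eq:small},
\begin{equation}\label{eq:tau}
\tau^2\le\big(m(1+\tfrac43\beta)+O(\eps)\big)|\omega|^2 .
\end{equation}
In particular $\E|B|^2=O(|\omega|^2)$ by \eqref{eq:size}, and so
\begin{equation}\label{eq:qq0}
\E\,\q(B)=\E\,\q_0(B)+O(\eps)|\omega|^2 .
\end{equation}

Next, put $d=m(\gamma-1)$ and $\varsigma=Q+\frac14-p>0$. Since $d=p-m-\beta$,
\begin{equation}\label{eq:d}
3-d=\tfrac34+\beta+\varsigma .
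\end{equation}
Let $\mu=\sum_jl_jR_{jj}$ and $\nu=\E|\ell|^2$. By \eqref{eq:first} we have $\tr B=-\tau-t\ell$ and $\E\ell=-\mu$. Hence
\[
\E|\tr B|^2=\tau^2-2t\tau\mu+t^2\nu,\qquad\re\E\big[\bar\ell\tr B\big]=\tau\mu-t\nu .
\]
Substituting in \eqref{eq:Eq}, we obtain
\begin{equation}\label{eq:expand}
\frac1\gamma\,\E\,\q_0(B)=\frac dm\tau^2+2\beta\Big(1-\frac{2d}3\Big)\tau\mu-(c_1-c_2)\nu-3|\omega|^2,
\end{equation}
where
\[
c_1=\tfrac49m\beta^2(3-d)>0,\qquad c_2=\frac{\beta(\beta-1)}\gamma .
\]

We claim that
\begin{equation}\label{eq:claim}
(c_1-c_2)\Big(1+\frac2m\Big)\ge c_1,\qquad\text{that is,}\qquad\frac{2c_1}m\ge c_2\Big(1+\frac2m\Big).
\end{equation}
This is clear if $\beta\le1$. If $\beta>1$, then $\gamma\ge\frac23$ gives $c_2(1+\frac2m)\le3\beta(\beta-1)$, while \eqref{eq:d} gives $2c_1/m\ge\frac89\beta^2(\frac34+\beta)$. The difference of these two bounds is $\beta(\frac89\beta^2-\frac73\beta+3)$. It is positive, as the quadratic factor has negative discriminant. This proves \eqref{eq:claim}, and in particular $c_1-c_2>0$.

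By \eqref{eq:moments} and the Cauchy--Schwarz inequality,
\[
\nu=\mu^2+2\sum_{j,k}l_jl_kR_{jk}^2-2\rho^2\ge\mu^2+2\sum_j(l_jR_{jj})^2-2\rho^2\ge\Big(1+\frac2m\Big)\mu^2-2\rho^2 .
\]
Now $c_1-c_2=O(\beta)$, and $\beta\rho^2=O(\eps)|\omega|^2$ by \eqref{eq:small}. Together with \eqref{eq:claim}, this yields
\[
(c_1-c_2)\nu\ge c_1\mu^2-O(\eps)|\omega|^2 .
\]
We insert this in \eqref{eq:expand} and maximize over $\mu\in\R$:
\begin{align*}
\frac1\gamma\,\E\,\q_0(B)&\le\frac{\tau^2}m\Big(d+\frac{(3-2d)^2}{4(3-d)}\Big)-3|\omega|^2+O(\eps)|\omega|^2\\
&=\frac{9\tau^2}{4m(3-d)}-3|\omega|^2+O(\eps)|\omega|^2 .
\end{align*}
Finally, \eqref{eq:tau}, \eqref{eq:qq0} and \eqref{eq:d} give
\[
\frac{\E\,\q(B)}{\gamma|\omega|^2}\le\frac{3(\frac34+\beta)}{\frac34+\beta+\varsigma}-3+O(\eps)\le-\frac{3\varsigma}{p+1}+O(\eps).
\]
This is negative for small $\eps$, and Lemma \ref{lem:gauss} applies.
\end{proof}

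We fix such an $\eps$ and pass to matrices that are degenerate or slightly indefinite. For $\delta\in[0,1]$, define
\[
K_\delta=\{A\in\Sym:\tr A>0,\ A\ge-\delta(\tr A)I\},\qquad
F_\delta(A)=\begin{cases}\Phi(A)&\text{if }A\in K_\delta,\\ \Phi(-A)&\text{if }-A\in K_\delta,\\ 0&\text{otherwise.}\end{cases}
\]
The set $\mathcal K=\{(A,\delta):A\in K_\delta,\ \tr A=1\}$ is compact, and $F_\delta(A)\le C|A|^p$. It follows that $(A,\delta)\mapsto F_\delta(A)$ is upper semicontinuous on $\Sym\times[0,1]$.

\begin{lem}\label{lem:delta}
There is $\delta=\delta(n,p)>0$ such that $F_\delta$ is reducible at every point of $K_\delta\cup(-K_\delta)$.
\end{lem}

\begin{proof}
By homogeneity and symmetry, we only need to consider $A\in K_\delta$ with $\tr A=1$. Let $\mathcal O$ be the set of those $(A,\delta)\in\mathcal K$ such that $F_\delta^\psi(A)<\Phi(A)$ for some $\psi$. By Fatou's lemma and the continuity of $\Phi$, it is open in $\mathcal K$. Since $\mathcal K$ is compact, it suffices to show that $\mathcal O$ contains every $(A,0)\in\mathcal K$.

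If $A>0$, this is Lemma \ref{lem:key}. Otherwise, let $e$ be a unit vector in $\ker A$, let $N=X_e$, and choose a real $\psi\in C_c^\infty(\ball)$ with $NN\psi\not\equiv0$. Since $\int NN\psi=0$, the set $Z=\{NN\psi<0\}$ has positive measure. For small $r>0$ the matrix $A+r\hess\psi$ has positive trace everywhere, and
\[
\langle(A+r\hess\psi)e,e\rangle=r\,NN\psi<0\qquad\text{on }Z .
\]
Hence $F_0(A+r\hess\psi)$ vanishes on $Z$. Elsewhere it is at most $\Phi(A+r\hess\psi)$, which tends uniformly to $\Phi(A)$. Thus
\[
\limsup_{r\to0^+}F_0^{r\psi}(A)\le\Big(1-\frac{|Z|}{|\ball|}\Big)\Phi(A)<\Phi(A).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:main}
Let $p$ satisfy \eqref{eq:range2}, and let $\Lambda=1+1/\delta$, with $\delta$ as in Lemma \ref{lem:delta}. For every $v\in C^\infty(\overline\Omega)$ and $\eta>0$ there is a sequence $u_k\in v+C_c^\infty(\Omega)$, with $|u_k-v|\le\eta$, which converges uniformly and in $\sob(\Omega)$. Its limit $u$ satisfies
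\[
L_au=0\qquad\text{a.e.\ in }\Omega,
\]
for some measurable symmetric coefficients with $I\le a\le\Lambda I$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:delta}, the assumptions of Lemma \ref{lem:step} hold for $\U=\Sym$, $F=F_\delta$ and $K=K_\delta\cup(-K_\delta)$. Starting from $u_0=v$, define $u_{k+1}=u_k+\phi_k$, where $\phi_k$ is given by that lemma with tolerance $2^{-k-1}\eta$. Since $F_\delta$ vanishes outside $K$, we have $\mathcal I(u_k)=\int_\Omega F_\delta(\hess u_k)$. So \eqref{eq:step} gives
\[
\int_\Omega F_\delta(\hess u_k)\le(1-\theta)^k\,\mathcal I(v),\qquad\int_\Omega|\nabla^2\phi_k|^p\le C(1-\theta)^k\,\mathcal I(v).
\]
Hence $u_k$ and $\nabla u_k$ converge uniformly, and $\nabla^2u_k$ converges in $L^p$. Let $u$ be the limit. Along a subsequence, at almost every point,
\[
\hess u_k\to A:=\hess u\qquad\text{and}\qquad F_\delta(\hess u_k)\to0 .
\]
At such a point $A$ is not in the interior of $K$, where $F_\delta$ is continuous and positive.

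We now define $a$ at these points. If $\tr A=0$, let $a=I$. Otherwise, let $\lambda$ be the smallest eigenvalue of $A$ when $\tr A>0$, and the largest one when $\tr A<0$. As $A$ is not interior to $K$, we have $-\lambda/\tr A\ge\delta$. Let $\Pi$ be the orthogonal projection onto the eigenspace of $\lambda$, and set
\[
a=I-\frac{\tr A}\lambda\,\frac{\Pi}{\tr\Pi}.
\]
Then $a$ is a Borel function of $A$, it satisfies $I\le a\le(1+1/\delta)I$, and $\tr(aA)=0$.
\end{proof}

\begin{rmk}
In $\R^m$ the bracket matrix $\omega$ vanishes, and only Case 1 of Lemma \ref{lem:key} is available. For small $\eps$ that case covers all of $\Sym_+$ when $p<m$, and it misses the identity matrix when $p>m$. This agrees with the classical ABP exponent. The whole gain beyond $m$ comes from the term $3|\omega|^2$ in \eqref{eq:gain}. Note also that $\Lambda$ is obtained by compactness, so the proof gives no numerical value for it.
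\end{rmk}

\begin{proof}[Proof of Theorems \ref{thm:intro2} and \ref{thm:intro3}]
Choose a ball $\Omega'$ with closure in $\Omega$, and $v\in C_c^\infty(\Omega')$ with $\max v=2$. Apply Theorem \ref{thm:main} in $\Omega'$ with $\eta=1$. Outside $\Omega'$, extend $u_k$ and $u$ by zero and $a$ by $I$. Since $u_k\in C_c^\infty(\Omega')$, the convergence $u_k\to u$ holds uniformly and in $\sob(\Omega)$. Moreover $\sup u\ge1$. This proves Theorem \ref{thm:intro2}.

For Theorem \ref{thm:intro3}, observe that $L_au_k=L_a(u_k-u)\to0$ in $L^p(\Omega)$. The Euclidean mollifications of $a$ satisfy the same ellipticity bounds and converge to $a$ in $L^p(\Omega)$. As each $\hess u_k$ is bounded, we can pick a mollification $a_k$ with
\[
\|L_{a_k}u_k-L_au_k\|_{L^p(\Omega)}\le1/k .
\]
Dividing $u_k$ by $\sup u_k\ge1$ completes the proof.
\end{proof}

\end{document}
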